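\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathrsfs}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\D{\mathscr D}
\def\d{\mathrm{d}}
\def\e{\mathrm{e}}
\def\re{\mathop{\mathrm{Re}}\nolimits}
\def\im{\mathop{\mathrm{Im}}\nolimits}
\def\ltwo{\mathrm{L}^2}
\def\Wtwo{\mathrm{W}^{2,\infty}}
\def\Cc{C^\infty_{\rm c}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Spectral properties of Stark operators with periodic, almost periodic and
random potentials in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the operators $-\frac12\Delta-F\cdot x+V$ in $\ltwo(\R^d)$, with $F\ne0$ a
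constant electric field and $V$ a bounded potential with two bounded derivatives. We
prove that the spectrum is purely absolutely continuous, in every dimension and for
every field, if $V$ is periodic or almost periodic. The same holds almost surely if $V$
is of Anderson type, whatever the strength of the disorder and the law of the bounded
coupling constants. For almost periodic $V$, we also show that a time average of the
momentum satisfies a strict Mourre estimate on the whole real line. The case $d=1$ of
the spectral result dates from 1983. For $d\ge2$, earlier results required the force
exerted by $V$ to decay or to be weaker than the field.
\end{abstract}

\section{Introduction}

An electron in a solid exposed to a constant electric field $F\in\R^d\setminus\{0\}$ is
described by the Stark operator
$$
H=-\tfrac12\Delta-F\cdot x+V
$$
in $\ltwo(\R^d)$. Whether $H$ can have bound states, or any singular spectrum, is an old
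question. For crystals, it goes back to the ladders of G. H. Wannier \cite{Wan60} (see
the review \cite{Nen91}). For disordered media, it is the question whether an arbitrarily
weak field destroys Anderson localisation \cite{Kir86}.

In 1977, J. E. Avron and I. W. Herbst \cite{AH77} developed the spectral theory of $H$
for decaying potentials. In 1983, F. Bentosela, R. Carmona, P. Duclos, B. Simon,
B. Souillard and R. Weder \cite{BCD83} settled the case $d=1$: the spectrum is purely
absolutely continuous as soon as $V$, $V'$ and $V''$ are bounded. Their regularity
assumption was later weakened \cite{Kis00,Sah00,CK03}. It cannot be dropped, since random
point interactions produce pure point spectrum at weak field \cite{DSS85}. In dimension
$d\ge2$, the method of \'E. Mourre \cite{Mou81} applies at once if
$\|F\cdot\nabla V\|_\infty<|F|^2$, and there is a complete theory for one-body and
$N$-body potentials with decaying forces \cite{HMS95,AIIS20}. None of this covers a solid
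in a weak field. To our knowledge, that case has remained open for $d\ge2$, both for
random potentials and for smooth periodic potentials with a field in a general direction.

We settle it here. We prove that $H$ has purely absolutely continuous spectrum for all
$d\ge1$ and all $F\ne0$ when $V$ is the sum of an almost periodic function and of a
function with small averages along long segments, both with two bounded derivatives. This
class contains almost every realisation of the Anderson, Bernoulli--Anderson and random
displacement models with bounded parameters.

Our starting point is the method used by R. Tiedra de Aldecoa \cite{Tie15} for time changes
of horocycle flows. There, the natural conjugate operator has a commutator which is
positive only in the mean. It is replaced by its Birkhoff average, and unique ergodicity
makes the new commutator positive. For Stark operators, the natural conjugate operator is
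$F\cdot p$ with $p=-i\nabla$, and its commutator $|F|^2-F\cdot\nabla V$ has the same defect.
Two difficulties appear when $d\ge2$. First, a fast particle averages $V$ only in its
direction of motion, and it can be channelled between lattice planes. The averaged
potential depends on $d-1$ variables, and we treat it by induction on the dimension.
Second, no averaging takes place near the hyperplane where the kinetic energy is small.
This region is not compact, and states could travel along it. We exclude them with a
Carleman estimate whose weight bends away from the hyperplane.

Several other ideas are borrowed. The passage from a positive commutator to exponential
decay is due to R. Froese and I. W. Herbst \cite{FH82}. Bounded functions of the conjugate
operator are used as in \cite{GJ07,Ger08}, and Carleman weights are joined to estimates at
infinity in the spirit of \cite{Bur98}. The induction resembles the one behind the
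$N$-body Mourre estimate \cite{PSS81}.

The paper has two parts. Section \ref{Sec_average} contains the hypothesis on $V$
(Assumption \ref{ass_1}), its verification for random potentials (Lemma
\ref{Lemma_random}), and the averaging argument (Proposition \ref{Prop_far}). Section
\ref{Sec_spectrum} contains the weighted estimates (Propositions \ref{Prop_Carleman} and
\ref{Prop_decay}), the strict Mourre estimate for almost periodic potentials (Theorem
\ref{Thm_Mourre}) and the absolute continuity of the spectrum (Theorem \ref{Thm_spectrum}).

\section{Averaging of the force}\label{Sec_average}

The scalar product of $\ltwo(\R^d)$ is antilinear in its first argument,
$\langle x\rangle:=(1+|x|^2)^{1/2}$, and $1_B$ is the indicator function of a set $B$. We
write $\Wtwo$ for the real functions which are bounded together with their derivatives of
order one and two. If $V\in\Wtwo$, then $H$ is essentially self-adjoint on $\Cc(\R^d)$
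\cite[Thm.~X.38]{RS75}. Unless otherwise stated, $u$ denotes an element of the space $\D$ of
functions such that $\langle x\rangle^ku$ is in the Sobolev space of order two for all $k$.
By density, it is enough to check inequalities on $\D$ for $u\in\Cc(\R^d)$ or for Schwartz
functions. For $\ell>0$ and a unit vector $\omega$, we set
$$
f^{\ell,\omega}(x):=\frac1\ell\int_0^\ell\d s\,f(x+s\omega).
$$

\begin{Assumption}\label{ass_1}
One has $F\ne0$ and $V=V_0+W$ with $V_0,W\in\Wtwo$. The function $V_0$ is almost periodic
(a uniform limit of trigonometric polynomials), and for each $N\ge1$
\begin{equation}\label{eq_W}
\lim_{\ell\to\infty}\,\sup\big\{|W^{\ell,\omega}(x)|\,:\,|\omega|=1,~|x|\le\ell^N\big\}=0.
\end{equation}
\end{Assumption}

The second derivatives of $W^{\ell,\omega}$ are uniformly bounded. So, by interpolation,
\eqref{eq_W} also holds for $\nabla W^{\ell,\omega}$.

\begin{Lemma}\label{Lemma_random}
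Let $\Gamma\subset\R^d$ be a lattice, and let $(g_n)_{n\in\Gamma}$ be independent,
identically distributed random real functions of class $C^2$. Suppose that
$|\partial^\alpha g_n(x)|\le C\langle x\rangle^{-d-\varepsilon}$ for $|\alpha|\le2$, with
deterministic $C,\varepsilon>0$. Let $V_1\in\Wtwo$ be almost periodic. Then
$V:=V_1+\sum_ng_n(\,\cdot-n)$ satisfies almost surely Assumption \ref{ass_1} for all
$F\ne0$.
\end{Lemma}

\begin{proof}
The expectation $V_0$ of $V$ is almost periodic. With $W:=V-V_0$, the number
$W^{\ell,\omega}(x)$ is a sum of independent centred variables bounded by
$$
c_n:=\frac{2C}\ell\int_0^\ell\d s\,\langle x+s\omega-n\rangle^{-d-\varepsilon}.
$$
We have $\sum_nc_n=O(1)$ and $\sup_nc_n=O(1/\ell)$. By Hoeffding's inequality,
$|W^{\ell,\omega}(x)|>\ell^{-1/4}$ has probability at most $2\e^{-c\sqrt\ell}$. Now
$W^{\ell,\omega}(x)$ is $O(\ell)$-Lipschitz in $(x,\omega)$, and it changes by $O(1/\ell)$
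when $\ell$ changes by at most $1$. So it suffices to consider integers $\ell$ and points
$(x,\omega)$ in a net of mesh $\ell^{-2}$. The net has polynomial cardinality in $\ell$, and
the Borel--Cantelli lemma gives \eqref{eq_W}.
\end{proof}

A rotation and a dilation turn $H$ into a multiple of an operator of the same type with
$F=e_1$. In the proofs we therefore take
$$
H=\tfrac12p^2-x_1+V.
$$
A translation along $e_1$ turns $H-E$ into the operator $H$ associated with a translate of
$V$, and Assumption \ref{ass_1} is invariant under translations. We treat two settings
together:
\begin{enumerate}
\item[(A)] $W=0$ and $\rho(x):=\langle x_1\rangle$;
\item[(B)] $W$ is as in Assumption \ref{ass_1} and $\rho(x):=\langle x\rangle$.
\end{enumerate}
In setting (A), all the constants below are the same for all the translates of $V$.

For a smooth real function $\Phi$ and for $\beta\ge0$, we define the differential operators
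\begin{align}
H_\Phi&:=\e^\Phi H\e^{-\Phi}
=H+i\nabla\Phi\cdot p+\tfrac12\Delta\Phi-\tfrac12|\nabla\Phi|^2,\label{eq_HPhi}\\
H_\beta&:=\e^{\beta x_1}H\e^{-\beta x_1}=H+i\beta p_1-\tfrac12\beta^2.\nonumber
\end{align}
Since $i[H,p_1]=1-\partial_1V$, we have for $E,\nu\in\R$
\begin{equation}\label{eq_identity}
\|(H_\beta-E-i\nu)u\|^2
=\|(H-E-\tfrac12\beta^2)u\|^2+\|(\beta p_1-\nu)u\|^2+\beta\langle u,(1-\partial_1V)u\rangle.
\end{equation}

\begin{Lemma}\label{Lemma_basic}
Let $V\in\Wtwo$ and $\beta_0:=(1+\|V\|_\infty)^2$.
\begin{enumerate}
\item[(a)] For $z\in\C$, one has
$\|(\beta p_1-\im z)u\|\le\|(H_\beta-z)u\|+\|V\|_\infty\|u\|$. If $\beta\ge\beta_0$, then
$\|u\|\le\|(H_\beta-z)u\|$.
\item[(b)] There is $C$ such that, for all $\nu\in\R$, $\psi\in\Cc(\R^d)$ and smooth
$\theta\ge0$,
$$
\|\theta p\psi\|\le C\big\|(\rho^{1/2}\theta+|\nabla\theta|)\psi\big\|
+C\|\theta(H-i\nu)\psi\|.
$$
\end{enumerate}
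\end{Lemma}

\begin{proof}
For (a), use \eqref{eq_identity} with $V=0$, and then add $V$ as a bounded perturbation.
For (b), write
$$
\re\langle\theta^2\psi,(H-i\nu)\psi\rangle
=\tf12\|\theta\nabla\psi\|^2+\re\langle\psi\nabla\theta,\theta\nabla\psi\rangle
+\langle\theta\psi,(V-x_1)\theta\psi\rangle,
$$
and use $|V-x_1|\le C\rho$ and the Cauchy--Schwarz inequality.
\end{proof}

The induction concerns two properties of $H$. We state them for a general field, with
$$
D:=F\cdot\nabla V\quad\hbox{and}\quad D_T:=\frac1T\int_0^T\d t\,\e^{itH}D\e^{-itH}.
$$
\begin{enumerate}
\item[(M)] $\lim_{T\to\infty}\|D_T\|=0$.
\item[(C)] For each $\beta>0$ there is $K$ such that
$\|u\|\le K\|(\e^{\beta F\cdot x}H\e^{-\beta F\cdot x}-z)u\|$ for all $z\in\C$ and $u\in\D$.
\end{enumerate}
Property (M) plays the role which unique ergodicity has in \cite{Tie15}.

\begin{Lemma}\label{Lemma_equiv}
Let $V\in\Wtwo$.
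\begin{enumerate}
\item[(a)] Property {\rm(M)} holds if and only if for each $\eta>0$ there is $K$ such that
\begin{equation}\label{eq_M}
|\langle u,Du\rangle|\le\eta\|u\|^2+K\|(H-E)u\|^2\quad\hbox{for all $E\in\R$ and $u\in\D$.}
\end{equation}
\item[(b)] If {\rm(C)} holds, its constant can be chosen locally uniformly in $\beta>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The bound $\|\e^{-itH}u-\e^{-itE}u\|\le t\|(H-E)u\|$ gives
$$
|\langle u,(D-D_T)u\rangle|\le T\|D\|\,\|u\|\,\|(H-E)u\|.
$$
So (M) implies \eqref{eq_M}. Conversely, \eqref{eq_M} extends to the domain of $H$, and
then holds with $D_T$ in place of $D$. Take a Schwartz function $g$ on $\R$ of norm one,
and set $u_E:=\tau^{1/2}g\big(\tau(H-E)\big)u$ with $\tau:=\sqrt T$. We have
$\int\d E\,\|u_E\|^2=\|u\|^2$ and $\int\d E\,\|(H-E)u_E\|^2=C\tau^{-2}\|u\|^2$. Moreover,
Plancherel's theorem gives
$$
\int\d E\,\langle u_E,D_Tu_E\rangle
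=\int\d t\,|\widehat g(t)|^2\big\langle\e^{i\tau tH}u,D_T\e^{i\tau tH}u\big\rangle
=\langle u,D_Tu\rangle+O(\tau/T)\|u\|^2.
$$
Hence $\limsup_T\|D_T\|\le\eta$.

(b) Given $\beta,\beta'>0$ and $z'\in\C$, there is $z\in\C$ such that
$$
H_\beta-z=H_{\beta'}-z'+i(\beta/\beta'-1)(\beta'p_1-\im z').
$$
By Lemma \ref{Lemma_basic}(a), the last term can be absorbed if $\beta'$ is close to $\beta$.
\end{proof}

The next assumption is the induction hypothesis. It is void for $d=1$, and Theorem
\ref{Thm_Mourre} will show that it always holds.

\begin{Assumption}\label{ass_2}
In dimension $d-1$, properties {\rm(M)} and {\rm(C)} hold for all nonzero fields and all
almost periodic potentials in $\Wtwo$.
\end{Assumption}

We write $H^U$ and $H^U_\beta$ for the operators $H$ and $H_\beta$ with $V$ replaced by $U$.

\begin{Lemma}\label{Lemma_product}
Let Assumption \ref{ass_2} hold, and let $U\in\Wtwo$ be almost periodic and constant in the
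direction of a unit vector $\omega$. Then $H^U$ has the properties {\rm(M)} and {\rm(C)}.
\end{Lemma}

\begin{proof}
Write $x=x'+t\omega$ and $e_1=F'+F''\omega$ with $x',F'\perp\omega$. If $F'=0$, then
$\partial_1U=0$. In that case (M) is trivial, and (C) follows from \eqref{eq_identity}.

Let $F'\ne0$. Then $H^U=H'+H''$, where $H'$ is a Stark operator on $\omega^\perp$ with field
$F'$, and $H''=\frac12q^2-F''t$ with $q:=-i\partial_t$. The force $F'\cdot\nabla U$ commutes
with $H''$, so (M) for $H'$ gives (M) for $H^U$. Next, $H^U_\beta=H'_\beta+H''_\beta$ with
$$
H'_\beta=\e^{\beta F'\cdot x'}H'\e^{-\beta F'\cdot x'}\quad\hbox{and}\quad
H''_\beta=\tfrac12q^2-F''(t-i\beta q)-\tfrac12(\beta F'')^2.
$$
We claim that an isometry of $\ltwo(\R)$ into another $\ltwo$-space intertwines $H''_\beta$
with the multiplication by a complex function. If $F''=0$, take the Fourier transform. If
$F''\ne0$, first remove $\frac12q^2$ by conjugation with $\e^{iq^3/(6F'')}$. Then take scalar
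products with the Gaussians $\e^{-(t-t_0)^2/(2\beta)+iq_0t}$, $(t_0,q_0)\in\R^2$. Once
normalised, they form a resolution of the identity, and they are eigenfunctions of
$(t-i\beta q)^*=t+\beta\partial_t$. This proves the claim. The isometry turns $H^U_\beta-z$
into a family of operators $H'_\beta-z'$ with $z'\in\C$, and (C) for $H'$ applies to each of
them with the same constant.
\end{proof}

We now average the conjugate operator $p_1$ along the straight line followed by a particle
of large momentum $v$. Up to a constant, the result is the operator $p_1-\partial_1S$, with
$S$ as in the following proof.

\begin{Lemma}\label{Lemma_average}
Let Assumptions \ref{ass_1} and \ref{ass_2} hold, and let $\eta>0$ and
$\beta_1\in(0,\beta_0]$. There is $K$ with the following property. For each $\varepsilon>0$
there is $v_0\ge1$ such that, for all $v\in\R^d$, $\beta\in[\beta_1,\beta_0]$ and $\nu\in\R$,
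\begin{align*}
|\langle u,\partial_1Vu\rangle|
&\le\eta\|u\|^2+K\big(\|Hu\|^2+\varepsilon\|(p-v)u\|^2+\|1_{\Sigma_v}u\|^2\big),\\
\|u\|^2&\le K\big(\|(H_\beta-i\nu)u\|^2+\varepsilon\|(p-v)u\|^2+\|1_{\Sigma_v}u\|^2\big).
\end{align*}
Here $\Sigma_v:=\{\rho\ge|v|^8\}$ if $|v|\ge v_0$, and $\Sigma_v:=\R^d$ if $|v|<v_0$.
\end{Lemma}

\begin{proof}
The case $|v|<v_0$ is trivial. By compactness of the sphere, it suffices to treat
$v=|v|\omega$ with $\omega$ in a neighbourhood of a given $\omega_0$, provided that this
neighbourhood does not depend on $\varepsilon$.

As $\ell\to\infty$, the functions $V_0^{\ell,\omega_0}$ converge uniformly to an almost
periodic function $U$ which is constant in the direction $\omega_0$. Indeed, this is clear for
trigonometric polynomials. The second derivatives stay bounded, so $U\in\Wtwo$ and the
gradients also converge uniformly. By Lemmas \ref{Lemma_equiv} and \ref{Lemma_product}, there
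is $K_0$ such that
\begin{equation}\label{eq_U}
|\langle u,\partial_1Uu\rangle|\le\tfrac\eta2\|u\|^2+K_0\|H^Uu\|^2,\qquad
\|u\|\le K_0\|(H^U_\beta-i\nu)u\|.
\end{equation}
Take $\gamma>0$ with $3\gamma+36K_0\gamma^2\le\eta/2$ and $3K_0\gamma\le1/2$. Fix $\ell$ and a
neighbourhood of $\omega_0$ on which $\|V_0^{\ell,\omega}-U\|_{C^1}\le\gamma$. With
$\ell':=|v|^{1/2}$, set $\overline V:=V_0^{\ell,\omega}+W^{\ell',\omega}$ and
$$
S(x):=\frac1{|v|}\int_0^\ell\d s\,\Big(1-\frac s\ell\Big)V_0(x+s\omega)
+\frac1{|v|}\int_0^{\ell'}\d s\,\Big(1-\frac s{\ell'}\Big)W(x+s\omega).
$$
Below, $o(1)$ refers to the limit $|v|\to\infty$. We have
$v\cdot\nabla S=\overline V-V$ and $\|S\|_{\Wtwo}=o(1)$. By \eqref{eq_W}, for large $|v|$,
\begin{equation}\label{eq_Vbar}
|\overline V-U|+|\nabla(\overline V-U)|\le2\gamma+C1_{\Sigma_v}.
\end{equation}
For $\beta\in[0,\beta_0]$, conjugation by $\e^{iS}$ replaces $p$ by $p+\nabla S$, so that
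\begin{equation}\label{eq_gauge}
\e^{-iS}H_\beta\e^{iS}=H^U_\beta+(\overline V-U)+\nabla S\cdot(p-v)+o(1),
\end{equation}
where the last term is a multiplication operator of small norm. Therefore
$\widetilde u:=\e^{-iS}u$ satisfies
\begin{equation}\label{eq_tilde}
\|(H^U_\beta-i\nu)\widetilde u\|
\le\|(H_\beta-i\nu)u\|+3\gamma\|u\|+C\|1_{\Sigma_v}u\|+o(1)\|(p-v)u\|.
\end{equation}
With the second estimate in \eqref{eq_U}, this gives the second claim.

For the first claim, we use the identity
$$
\big\langle u,\partial_1(\overline V-V)u\big\rangle
=\big\langle u,i[H,\partial_1S]u\big\rangle
-\re\big\langle u,\nabla\partial_1S\cdot(p-v)u\big\rangle.
$$
Its right-hand side is $o(1)\|u\|\big(\|Hu\|+\|(p-v)u\|\big)$. Since $|\widetilde u|=|u|$, we
get from \eqref{eq_Vbar}
$$
|\langle u,\partial_1Vu\rangle|\le|\langle\widetilde u,\partial_1U\widetilde u\rangle|
+3\gamma\|u\|^2+C\|1_{\Sigma_v}u\|^2+o(1)\big(\|Hu\|^2+\|(p-v)u\|^2\big).
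$$
It remains to insert the first estimate in \eqref{eq_U}, and \eqref{eq_tilde} with
$\beta=\nu=0$.
\end{proof}

The momentum is large outside the sets
$$
B_R(\nu):=\big\{x\in\R^d:|x_1+i\nu|\le R\rho(x)^{1/4}\big\}\subset B_R:=B_R(0),\qquad R\ge1.
$$
The unit neighbourhood of $B_R(\nu)$ is contained in $B_{3R}(\nu)$. In setting (A), $B_R$ is a
slab, and $B_R(\nu)$ is empty for large $|\nu|$.

\begin{Proposition}[Estimates at large momentum]\label{Prop_far}
Let Assumptions \ref{ass_1} and \ref{ass_2} hold, and let $\eta>0$ and
$\beta_1\in(0,\beta_0]$. There are $K$ and $R$ such that, for all
$\beta\in[\beta_1,\beta_0]$ and $\nu\in\R$,
\begin{align}
|\langle u,\partial_1Vu\rangle|&\le\eta\|u\|^2+K\|Hu\|^2+K\|1_{B_R}u\|^2,\label{eq_farM}\\
\|u\|^2&\le K\|(H_\beta-i\nu)u\|^2+K\|1_{B_R(\nu)}u\|^2.\label{eq_farC}
\end{align}
\end{Proposition}

\begin{proof}
Take a real $\chi\in\Cc(\R^d)$ of norm one supported in the unit ball. For $L\ge1$, set
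$\chi_L:=L^{d/2}\chi(L\,\cdot\,)$ and
$$
u_v(x):=(2\pi)^{-d/2}\int\d x'\,\chi_L(x-x')\,\e^{iv\cdot(x-x')}u(x').
$$
The map $u\mapsto u_v$ commutes with $p$, and the functions $V-x_1$ and $\partial_1V$ are
Lipschitz. So Plancherel's theorem in the variable $v$ gives, for $\beta\in[0,\beta_0]$ and
$k=1,2$,
\begin{gather*}
\int\d v\,|u_v|^2=\chi_L^2*|u|^2,\qquad
\int\d v\,\|\langle p-v\rangle^ku_v\|^2\le CL^{2k}\|u\|^2,\\
\int\d v\,\|(H_\beta-i\nu)u_v\|^2\le2\|(H_\beta-i\nu)u\|^2+CL^{-2}\|u\|^2,\\
\Big|\langle u,\partial_1Vu\rangle-\int\d v\,\langle u_v,\partial_1Vu_v\rangle\Big|
\le CL^{-1}\|u\|^2.
\end{gather*}
We apply Lemma \ref{Lemma_average}, with $\eta/2$ in place of $\eta$, to each $u_v$, and we
integrate in $v$. Only the terms containing $\Sigma_v$ remain to be estimated. On
$\Sigma_v\setminus B_R(\nu)$, we have
$|x_1+i\nu|\ge R\langle v\rangle^2\langle v_0\rangle^{-2}$. On the other hand, the definition
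of $H_\beta$ gives
$$
\|(x_1+i\nu)u_v\|\le\|(H_\beta-i\nu)u_v\|+C\langle v\rangle^2\|\langle p-v\rangle^2u_v\|.
$$
It follows that
$$
\int\d v\,\|1_{\Sigma_v}u_v\|^2\le\|1_{B_{3R}(\nu)}u\|^2
+C\langle v_0\rangle^4R^{-2}\big(\|(H_\beta-i\nu)u\|^2+L^4\|u\|^2\big).
$$
The constant $K$ of Lemma \ref{Lemma_average} does not depend on $\varepsilon$. So we can choose
$L$ large, then $\varepsilon$ small (which fixes $v_0$), and then $R$ large, to make all the
error terms proportional to $\|u\|^2$ as small as we wish. This proves both estimates, with
$3R$ in place of $R$.
\end{proof}

\section{Absolutely continuous spectrum}\label{Sec_spectrum}

Proposition \ref{Prop_far} says nothing on the non-compact set $B_R$. We control this set with
exponential weights in the variable
$$
y:=x_1-\delta\rho^{1/2},\qquad0\le\delta\le1.
$$
We have $\nabla y=e_1+O(\delta\rho^{-1/2})$, and the second derivatives of $y$ are
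$O(\delta)$. If $\delta>0$ and $\beta>0$, then $\e^{\beta y}$ decays on $B_R$ faster than any
power of $\rho$.

\subsection{Commutators and exponential weights}

For $\lambda\ge1$, we define the functions of $p_1$
$$
b:=\langle p_1/\lambda\rangle^{-3/4}\quad\hbox{and}\quad
a:=\int_0^{p_1}\d t\,\langle t/\lambda\rangle^{-3/2}.
$$
They satisfy
\begin{equation}\label{eq_ab}
\|a\|\le C\lambda,\qquad a^2\le p_1a,\qquad p_1^2b^2\le p_1a,\qquad
1\le C\big(b^2+\lambda^{-2}p_1a\big).
\end{equation}
We need a standard commutator expansion (compare \cite{GJ07,Ger08}).

\begin{Lemma}\label{Lemma_expansion}
There is a constant $C$ such that, for all $\lambda\ge1$ and all bounded functions $h$,
\begin{enumerate}
\item[(a)] $[h,b]=Qb$ with $\|Q\|\le C\lambda^{-1}\|\partial_1h\|_\infty$,
\item[(b)] $i[h,a]=-b(\partial_1h+Q')b$ with $\|Q'\|\le C\lambda^{-1}\|\partial_1^2h\|_\infty$,
\end{enumerate}
provided that the derivatives involved are bounded. The same holds for $h=x_1$.
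\end{Lemma}

\begin{proof}
Set $P:=p_1/\lambda$ and $G_\zeta:=(\zeta-P)^{-1}$. We use the Helffer--Sj\"ostrand formula for
commutators. A symbol $g$ of order $m$ has an almost analytic extension $\widetilde g$ with
$|\overline\partial\widetilde g(\zeta)|\le C_k\langle\zeta\rangle^{m-1-k}|\im\zeta|^k$, and
$\|G_\zeta b^{-1}\|\le C\langle\zeta\rangle^{3/4}|\im\zeta|^{-1}$.

In (a), we have $m=-3/4$, and $[h,b]b^{-1}$ is an integral over $\C$ of
$\overline\partial\widetilde g\,G_\zeta[h,P]G_\zeta b^{-1}$. The norm of the integrand is at
most $C\lambda^{-1}\|\partial_1h\|_\infty\langle\zeta\rangle^{-3}$.

In (b), we have $a=\lambda g(P)$ with $m=0$. Commuting once more, we get
$i[h,a]=-b^2\partial_1h+bQ''b$, where $Q''$ is an integral of
$\lambda\,\overline\partial\widetilde g\,b^{-1}G_\zeta^2[[h,P],P]G_\zeta b^{-1}$. The norm of
this integrand is at most $C\lambda^{-1}\|\partial_1^2h\|_\infty\langle\zeta\rangle^{-5/2}$.
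We conclude by applying (a) to $\partial_1h$. For $h=x_1$, both claims follow by
differentiating $a$ and $b$.
\end{proof}

A steep weight gives a lower bound for every potential, by Lemma \ref{Lemma_basic}(a). Outside
$B_R$, every positive slope is admissible, by \eqref{eq_farC}. The next result joins these two
facts.

\begin{Proposition}[Carleman estimate]\label{Prop_Carleman}
Let Assumptions \ref{ass_1} and \ref{ass_2} hold, let $\beta_1\in(0,\beta_0]$ and $\nu_0\ge0$,
and let $R$ be as in \eqref{eq_farC}. There are $\delta_0\in(0,1]$, $\Lambda\ge1$ and $C$ with
the following property. Let $\delta\in[0,\delta_0]$, and let $\Phi=\phi(y)$ with $\phi$ smooth
and
$$
\beta_1\le\phi'\le\beta_0,\qquad|\phi''|\le\Lambda^{-2},\qquad
\phi'=\beta_0~\hbox{ on }~y(B_R).
$$
Then $\|\e^\Phi\psi\|\le C\|\e^\Phi(H-i\nu)\psi\|$ for all $\psi\in\Cc(\R^d)$ and
$|\nu|\le\nu_0$.
\end{Proposition}

\begin{proof}
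Set $u:=\e^\Phi\psi$ and $f:=(H_\Phi-i\nu)u$. Take $\chi_j:=\chi(y/\Lambda-j)$,
$j\in\mathbb Z$, with $\chi\in\Cc(-1,1)$ real and $\sum_j\chi_j^2=1$. Set $s_j:=\beta_0$ if the
support of $\chi_j$ meets $B_R$, and $s_j:=\phi'(j\Lambda)$ otherwise. Then
$|\phi'(y)-s_j|\le2/\Lambda$ on the support of $\chi_j$. Lemma \ref{Lemma_basic}(a) and
\eqref{eq_farC} give in both cases
$$
\|\chi_ju\|+\|p_1\chi_ju\|\le C\|(H_{s_j}-i\nu)\chi_ju\|,
$$
with $C$ independent of $j$, $\delta$ and $\Lambda$. By \eqref{eq_HPhi}, the function
$(H_{s_j}-i\nu)\chi_ju-\chi_jf$ vanishes outside the support of $\chi_j$ and is bounded
pointwise by
$$
C(\delta+\Lambda^{-1})\big(|u|+|p_1u|+\rho^{-1/2}|pu|\big).
$$
Lemma \ref{Lemma_basic}(b) with $\theta=\rho^{-1/2}\e^\Phi$ gives
$\|\rho^{-1/2}pu\|\le C(\|u\|+\|f\|)$. Summing the squares over $j$, we obtain
$$
\|u\|^2+\|p_1u\|^2\le C\|f\|^2+C(\delta+\Lambda^{-1})^2\big(\|u\|^2+\|p_1u\|^2\big).
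$$
The claim follows for $\delta$ and $\Lambda^{-1}$ small.
\end{proof}

\subsection{Absolutely continuous spectrum}

In setting (A), let $H_n$ be the operators associated with arbitrary translates of $V$. In
setting (B), let $H_n:=H$. We say that a sequence $\psi_n\in\Cc(\R^d)$ \emph{carries no flux}
if, for some $s\ge0$,
\begin{equation}\label{eq_flux}
\sup_n\|\rho^{-s}\psi_n\|<\infty\quad\hbox{and}\quad
\lim_{n\to\infty}\big(1+\|\psi_n\|\big)\|H_n\psi_n\|=0.
\end{equation}
The norms $\|\psi_n\|$ need not be bounded. We show that such a sequence decays exponentially
in $y$, and then that it tends to zero locally.

\begin{Proposition}[Exponential decay]\label{Prop_decay}
Let Assumptions \ref{ass_1} and \ref{ass_2} hold. There is $\beta\in(0,1]$ such that, for each
$\delta\in(0,1]$ and each sequence $(\psi_n)$ carrying no flux,
$$
\sup_{X\ge1}\,\limsup_{n\to\infty}\big\|1_{\{\rho\le X\}}\e^{\beta y}\psi_n\big\|<\infty.
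$$
\end{Proposition}

\begin{proof}
Let $K\ge1$ and $R$ be as in \eqref{eq_farM} with $\eta=1/2$. Let $h$ be a $1$-Lipschitz
function with $1_{B_R}\le h\le1_{B_{3R}}$. For $\beta\in(0,1]$ and $X\ge1$, we define
$\Phi=\phi(y)$ and $\kappa$ by
$$
\e^{-\Phi}:=\e^{-\beta y}+\e^{-\beta X},\qquad
\kappa:=\big(1+\e^{\beta(y-X)}\big)^{-1/2}.
$$
Then $\Phi$ is bounded from above, $\phi'(y)=\beta\kappa^2$, and the first and second
derivatives of $\kappa$ are $O(\kappa)$. Until \eqref{eq_FH}, the constants $C$ depend only on
$d$ and $\|V\|_{\Wtwo}$. For $\psi\in\Cc(\R^d)$, we set
$$
u:=\e^\Phi\psi,\quad w:=\kappa u,\quad f:=\e^\Phi H\psi,\quad m:=\|bu\|,\quad
N:=\langle w,p_1aw\rangle^{1/2}.
$$
By \eqref{eq_ab} and Lemma \ref{Lemma_expansion}(a),
$$
\|aw\|\le N,\qquad\|bp_1w\|\le N,\qquad\|w\|\le C(m+N/\lambda).
$$
By \eqref{eq_HPhi}, we have
\begin{equation}\label{eq_Hu}
Hu=f-i\beta\kappa p_1w+\beta\kappa r\quad\hbox{with}\quad
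|r|\le C\big(|w|+\kappa\rho^{-1/2}|pu|\big).
\end{equation}
Lemma \ref{Lemma_basic}(b) with $\theta=\kappa\rho^{-1/2}\e^\Phi$ gives
$$
\|r\|\le C(\|w\|+\|f\|)\le C(m+N/\lambda+\|f\|).
$$

We estimate $I:=\langle u,i[H,a]u\rangle=-2\im\langle Hu,au\rangle$ in two ways. By Lemma
\ref{Lemma_expansion}(b), we have $\kappa au=aw+bQbu$ with $\|Q\|\le C$. So \eqref{eq_Hu}
implies
\begin{align}
I&\le-2\beta N^2+C\beta Nm+C\beta\|r\|(N+m)+C\lambda\|f\|\,\|u\|\nonumber\\
&\le-\beta N^2+C\beta m^2+C\|f\|^2+C\lambda\|f\|\,\|u\|\label{eq_upper}
\end{align}
if $\lambda$ is large enough. On the other hand, Lemma \ref{Lemma_expansion}(b) and
\eqref{eq_farM}, applied to $bu$, give
\begin{equation}\label{eq_lower}
I\ge m^2-\langle bu,\partial_1V\,bu\rangle-\frac C\lambda m^2
\ge\Big(\frac12-\frac C\lambda\Big)m^2-K\|Hbu\|^2-K\|hbu\|^2.
\end{equation}
By Lemma \ref{Lemma_expansion}(a) and \eqref{eq_Hu},
$$
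\|Hbu\|\le C\big(\|f\|+\beta N+(\beta+\lambda^{-1})m\big)\quad\hbox{and}\quad
\|hbu\|\le\|hu\|+C\lambda^{-1}m.
$$
We now fix $\beta$ small in terms of $C$ and $K$. Then the term $CK\beta^2N^2$ coming from
\eqref{eq_lower} is absorbed by the term $-\beta N^2$ of \eqref{eq_upper}, and we get for all
large $\lambda$
\begin{equation}\label{eq_FH}
\|bu\|^2\le CK\big(\|hu\|^2+\|f\|^2+\lambda\|f\|\,\|u\|\big).
\end{equation}

Apply this to $u_n:=\e^\Phi\psi_n$ and $H_n$. Since $\e^\Phi\le\e^{\beta X}$, the last two terms
tend to zero by \eqref{eq_flux}. Since $h\e^\Phi\le h\e^{\beta y}\le C_\delta\rho^{-s}$, the
first one is bounded. Hence $\limsup_n\|bu_n\|\le C'$, with $C'$ independent of $X$ and
$\lambda$.

Finally, let $\chi_X:=\chi(\rho/X)$, with $\chi$ smooth, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. For fixed $X$, the norms $\|p_1\chi_Xu_n\|$ are bounded, by Lemma
\ref{Lemma_basic}(b) and \eqref{eq_flux}. Moreover, \eqref{eq_ab} and Lemma
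\ref{Lemma_expansion}(a) give
$$
\|\chi_Xu_n\|\le C\|bu_n\|+C\lambda^{-1}\|p_1\chi_Xu_n\|.
$$
Letting $n\to\infty$ and then $\lambda\to\infty$, we get $\limsup_n\|\chi_Xu_n\|\le CC'$. This
is the claim, because $\e^{\beta y}\le2\e^\Phi$ on $\{\rho\le X\}$.
\end{proof}

\begin{Lemma}\label{Lemma_zero}
Let Assumptions \ref{ass_1} and \ref{ass_2} hold. If $(\psi_n)$ carries no flux, then
$\lim_n\|1_{\{\rho\le X_0\}}\psi_n\|=0$ for each $X_0\ge1$.
\end{Lemma}

\begin{proof}
Take $\beta$ from Proposition \ref{Prop_decay}. We use Proposition \ref{Prop_Carleman} with
$\beta_1=\beta$, $\nu_0=0$ and $\delta=\delta_0$. The set $y(B_R)$ is bounded from above, so
there is a concave admissible $\phi$ with $\phi'=\beta$ near $+\infty$. Then
$\e^\Phi\le C\e^{\beta y}$. With $\chi_X$ as above, we obtain
$$
\|\e^\Phi\chi_X\psi_n\|\le C\|\e^\Phi\chi_XH_n\psi_n\|
+CX^{-1}\big\|1_{\{\rho\le2X\}}\e^\Phi(|p\psi_n|+|\psi_n|)\big\|.
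$$
The first term on the right tends to zero. By Lemma \ref{Lemma_basic}(b) with
$\theta=\chi_{2X}\e^\Phi$ and by Proposition \ref{Prop_decay}, the upper limit of the second one
is at most $CX^{-1/2}$, with $C$ independent of $X$. As $\e^\Phi$ is bounded away from zero on
$\{\rho\le X_0\}$, the claim follows by letting $X\to\infty$.
\end{proof}

We can now close the induction. This yields the analogue, for Stark operators, of the averaged
conjugate operator of \cite{Tie15}.

\begin{Theorem}[Strict Mourre estimate]\label{Thm_Mourre}
Let $d\ge1$, let $F\ne0$, and let $V\in\Wtwo$ be almost periodic. Then $H$ has the properties
{\rm(M)} and {\rm(C)}. In particular, for all large $T$, the operator
$$
A_T:=\frac1T\int_0^T\d t\,\e^{itH}(F\cdot p)\e^{-itH}
$$
is a bounded perturbation of $F\cdot p$ which satisfies $i[H,A_T]\ge\frac12|F|^2$.
\end{Theorem}

\begin{proof}
We argue by induction on $d$. So Assumption \ref{ass_2} holds, and we work in setting (A).

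To prove (C), we may suppose that $\beta<\beta_0$, by Lemma \ref{Lemma_basic}(a). After a
translation, we may also suppose that $z=i\nu$. Take $\beta_1=\beta$ in \eqref{eq_farC}. There
is $\nu_0$ such that $B_R(\nu)$ is empty for $|\nu|>\nu_0$, and for these $\nu$ the estimate
\eqref{eq_farC} is the desired one. For $|\nu|\le\nu_0$, we use Proposition \ref{Prop_Carleman}
with $\delta=0$. Since $B_R$ is a slab, we can take $\phi'=\beta$ outside a compact interval.
Then $\Phi-\beta x_1$ is bounded, and (C) follows.

If (M) fails, then \eqref{eq_M} fails for some value $2\eta$ and all $K$. After translations,
we obtain translates $V_n$ of $V$ and unit vectors $\psi_n\in\Cc(\R^d)$ such that
$$
|\langle\psi_n,\partial_1V_n\psi_n\rangle|>2\eta+n\|H_n\psi_n\|^2.
$$
The left-hand side is bounded, so $(\psi_n)$ carries no flux. Lemma \ref{Lemma_zero} gives
$\|1_{B_R}\psi_n\|\to0$ for each $R$, which contradicts \eqref{eq_farM}.

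Finally, the commutator $i[H,F\cdot p]=|F|^2-D$ is bounded, and translations preserve the domain
of $H$. Hence, on the domain of $F\cdot p$,
\begin{equation}\label{eq_acceleration}
\e^{itH}(F\cdot p)\e^{-itH}=F\cdot p+t\big(|F|^2-D_t\big).
\end{equation}
So $A_T-F\cdot p$ is bounded and $i[H,A_T]=|F|^2-D_T$, and the last claim follows from (M).
\end{proof}

Thus Assumption \ref{ass_2} holds in every dimension, and we arrive at our main result.

\begin{Theorem}[Absolutely continuous spectrum]\label{Thm_spectrum}
Let $d\ge1$, and let $F$ and $V$ satisfy Assumption \ref{ass_1}. Then the spectrum of
$H=-\frac12\Delta-F\cdot x+V$ is purely absolutely continuous and equal to $\R$.
\end{Theorem}

\begin{proof}
We work in setting (B), and we write $E^H$ for the spectral measure of $H$. We first recall the
usual trace measure. Let $I$ be a bounded interval and $\psi=E^H(I)\psi$. The functions
$\psi^{(k)}:=H^k\psi$ satisfy $\|\psi^{(k)}\|\le C_I^k\|\psi\|$ and
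$$
\Delta\psi^{(k)}=2(V-x_1)\psi^{(k)}-2\psi^{(k+1)}.
$$
Finitely many applications of the interior $\mathrm L^q$ estimates and of Sobolev's inequality,
on balls centred at $x$, give $|\psi(x)|\le C_I'\langle x\rangle^N\|\psi\|$ with $N=N(d)$.
Hence, with $s:=N+d$, the measure
$$
\mu(I):=\mathrm{Tr}\big(\rho^{-s}E^H(I)\rho^{-s}\big)
$$
is finite on bounded sets.

Suppose that $H$ has singular spectrum. The absolutely continuous subspace is closed, so there is
$g\in\Cc(\R^d)$ whose spectral measure $\mu_g$ has a nonzero singular part. By the differentiation
theorem for Radon measures \cite[Thm.~2.12]{Mat95}, there is $E\in\R$ such that the intervals
$I_n:=[E-\frac1n,E+\frac1n]$ satisfy
$$
\lim_{n\to\infty}n\,\mu_g(I_n)=\infty\quad\hbox{and}\quad
\sup_n\frac{\mu(I_n)}{\mu_g(I_n)}<\infty.
$$
The vectors $\psi_n:=\mu_g(I_n)^{-1}E^H(I_n)g$ then satisfy $\langle g,\psi_n\rangle=1$ and
$$
\|\psi_n\|^2=\frac1{\mu_g(I_n)},\qquad
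\|(H-E)\psi_n\|\le\frac{\|\psi_n\|}n,\qquad
\|\rho^{-s}\psi_n\|^2\le\frac{\mu(I_n)}{\mu_g(I_n)}.
$$
After a translation, we may suppose that $E=0$. Approximating each $\psi_n$ in the graph norm of
$H$ by an element of $\Cc(\R^d)$, we obtain a sequence which carries no flux and satisfies
$\langle g,\psi_n\rangle\to1$. This contradicts Lemma \ref{Lemma_zero}. So the spectrum is purely
absolutely continuous.

To identify the spectrum, take $E\in\R$ and $\gamma>0$. We use the construction in the proof of
Lemma \ref{Lemma_average} with $\omega=\omega_0=e_1$ and this value of $\gamma$. The operator $H^U$
is the sum of $H'':=\frac12p_1^2-x_1$ and of an operator in the other variables, so its spectrum
is $\R$. Choose a unit vector $u\in\Cc(\R^d)$ with $\|(H^U-E)u\|\le\gamma$, and set
$u_t:=\e^{-itH''}u$ and $v:=te_1$. The norms $\|(H^U-E)u_t\|$ and $\|(p-v)u_t\|$ do not depend on
$t$. Also $\|\rho u_t\|=O(t^2)$, so $\|1_{\Sigma_v}u_t\|\to0$ as $t\to\infty$. By \eqref{eq_Vbar}
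and \eqref{eq_gauge}, we get $\limsup_t\|(H-E)\e^{iS}u_t\|\le3\gamma$. Since $\gamma$ is arbitrary,
$E$ belongs to the spectrum of $H$.
\end{proof}

\begin{Remark}
(a) Theorem \ref{Thm_spectrum} applies to all periodic, quasi-periodic and limit-periodic
potentials in $\Wtwo$, with no arithmetic condition on the frequencies or on the direction of $F$.
By Lemma \ref{Lemma_random}, it applies almost surely to the Anderson potentials
$\sum_nq_ng(x-n)$ and to the random displacement potentials $\sum_ng(x-n-q_n)$, with $g$ real, of
class $C^2$ and compactly supported, and with $q_n$ bounded, independent and identically
distributed. The exceptional null set does not depend on $F$, and the law of $q_n$ may be singular.
For instance, the Bernoulli--Anderson model is localised at the bottom of its spectrum when $F=0$
\cite{BK05}, whereas it has no singular spectrum for any $F\ne0$.

(b) For almost periodic $V$, property {\rm(M)} and \eqref{eq_acceleration} show that
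$$
\lim_{t\to\infty}t^{-1}\big(\e^{itH}(F\cdot p)\e^{-itH}-F\cdot p\big)=|F|^2
$$
in operator norm. So, in the long run, the electron is accelerated along the field as in empty
space, uniformly in its initial state. The proof gives no rate of convergence. We do not claim this
uniform statement for random potentials.

(c) For $d=1$, the result of \cite{BCD83} needs no structure beyond the bounds on $V$, $V'$ and
$V''$. For $d\ge2$, our proof uses Assumption \ref{ass_1} in Lemma \ref{Lemma_average}, and we do
not know whether Theorem \ref{Thm_spectrum} holds for every $V\in\Wtwo$. Unbounded random
potentials, such as Poisson or Gaussian ones, are not covered either.
\end{Remark}

\end{document}
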